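\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\bl}{\operatorname{bl}}
\newcommand{\git}{/\!/}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\begin{document}

\title[Isotropy of cobordisms and weak factorization]
{Isotropy of cobordisms and the weak factorization theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

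\begin{abstract}
We give a short proof of weak factorization in characteristic zero, including
its normal crossings form. Starting from a birational cobordism, we remove the
finite isotropy groups of the $K^*$-action by induction on their largest order
$m$. The inductive step rests on one global construction, which divides all
weights by $m$ with remainder. Toric factorization, $\pi$-desingularization,
torification and toroidal geometry are not used.
\end{abstract}
\maketitle

\tableofcontents
\addtocounter{section}{-1}

\section{Introduction}

The purpose of this paper is to give a simpler proof of the following theorem
of W{\l}odarczyk \cite{W03} and Abramovich, Karu, Matsuki and W{\l}odarczyk
\cite{AKMW}. Throughout, $K$ is an algebraically closed field of characteristic
zero.

\begin{theorem}[Weak Factorization]\label{th:main}
Let $X$ and $Y$ be smooth complete varieties over $K$, and let
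$f\colon X\dashrightarrow Y$ be a birational map which identifies a dense open
set $U\subset X$ with an open subset of $Y$.
\begin{enumerate}
\item The map $f$ is the composite of a chain of birational maps
$$X=X_0\dashrightarrow X_1\dashrightarrow\cdots\dashrightarrow X_l=Y$$
of smooth complete varieties containing $U$, in which each map or its inverse
is the blow-up of a smooth center disjoint from $U$.
\item If $X\setminus U$ and $Y\setminus U$ are normal crossings divisors
(respectively, simple normal crossings divisors), the chain can be chosen so
that the same holds for every $X_i\setminus U$, and every center lying in $X_i$
has normal crossings with $X_i\setminus U$.
\item In both cases one can arrange that, for some $j$, the maps
$X_i\dashrightarrow X$ for $i\le j$ and $X_i\dashrightarrow Y$ for $i\ge j$ are
projective morphisms.
\end{enumerate}
\end{theorem}

Parts (1) and (2) form the main theorem of \cite{W03}. Part (3), a refinement
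from \cite{AKMW}, comes at no extra cost.

For surfaces the theorem is classical. For toric varieties it was proved by
W{\l}odarczyk \cite{W97} and by Morelli \cite{Mor}; see also \cite{AMR}.
W{\l}odarczyk \cite{W00} turned Morelli's cobordisms of fans into varieties with
a $K^*$-action, and so obtained a factorization through varieties with cyclic
quotient singularities. Two ways of removing these singularities are known. In
\cite{W03} and its shorter version \cite{W09}, Morelli's
$\pi$-desingularization algorithm is run in toric charts, and its centers are
shown not to depend on the charts. In \cite{AKMW} and \cite{AT} the action is
made toroidal, and the toric theorem is then applied. Thus both methods need the
combinatorics of the toric case, together with a device for globalizing it.

The strong form of the problem, in which all blow-ups precede all blow-downs, is
open in general as far as we know. See \cite{AP} for a weighted toric version
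and \cite{TZ} for projective threefolds.

Our proof also starts from a cobordism, but needs neither of these two further
ingredients. Its constructions are global from the outset, and its only
combinatorics is the table of $2\times2$ determinants in
Lemma~\ref{le:isotropy}. The new part is Section~\ref{se:lower}. Beyond basic
facts about quotients and blow-ups, we quote three general results: canonical
resolution of singularities, Luna's fundamental lemma, and the domination of a
modification by a blow-up. They are stated in Section~\ref{se:quoted}. The
sources of the ideas we borrow are listed in Section~\ref{se:comparison}.

\section{Main ideas}

\subsection{Cobordisms and their isotropy}
Let $K^*$ act on $B=\bA^n$ with weights $a_1,\ldots,a_n$ of both signs. Let
$B_+$ (respectively $B_-$) be the set where some coordinate of positive
(respectively negative) weight is nonzero. A birational cobordism breaks a
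birational map into steps which locally look like
$$B_-/K^*\dashrightarrow B_+/K^*.$$
If all $|a_i|\le1$, such a step is a smooth blow-up followed by a smooth
blow-down. So the only obstacle is the presence of nontrivial finite isotropy
groups. We call the largest of their orders the \emph{level}, and we lower it by
induction. To do this we keep the smooth $K^*$-varieties $B_\pm$ and pass to
their quotients only at the very end.

\subsection{Dividing the weights by the level}
Let the level be $m\ge2$. We adjoin a variable $s$ and replace each function $f$
of weight $d$ by $fs^{\fl{d/m}}$. This rule involves no coordinates. In
coordinates it gives the affine space $W=\bA^{n+1}$, on which a torus
$K^*\times H$ of dimension two acts with weights
$$(0,1)\quad\text{and}\quad(a_i,\fl{a_i/m}).$$
The $H$-weights are $0$ and $\pm1$. Hence the two $H$-quotients $M^+$ and $M^-$
of $W$ are smooth and have a common smooth blow-up. Each of them is again a
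cobordism for the remaining $K^*$-action. Beyond one particular step, both have
level less than $m$.

\begin{example}
Let $B=\bA^2$ have coordinates $x,y$ of weights $m,-b$, where $0<b<m$. Then $W$
has coordinates $s$, $xs$, $y/s$. The quotient $M^-$ is the plane with
coordinates $xy,y$, of weights $m-b,-b$. This is a step of the Euclidean
algorithm.
\end{example}

\subsection{Sketch of proof}
We consider smooth $K^*$-varieties $P$ without fixed points, and two moves
between them: crossing a cobordism, and blowing up a smooth invariant center.
Write $P\sim_mP'$ if $P$ and $P'$ are joined by moves of level at most $m$. The
construction above assigns to $P$ a variety $\Phi(P)$ of level less than $m$,
equal to $P$ if the level of $P$ is already less than $m$. We prove that
$$P\sim_mP'\quad\Longrightarrow\quad\Phi(P)\sim_{m-1}\Phi(P').$$
Now let $Z\to X$ be the blow-up of an ideal, with $Z$ and $X$ smooth. Resolution
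of singularities gives principal $K^*$-bundles $P\to X$ and $P'\to Z$ with
$P\sim_mP'$ for some $m$. By induction $P\sim_1P'$, and dividing by $K^*$ gives
the factorization.

\section{Preliminaries}

\subsection{Basic notation and terminology}\label{se:notation}
Varieties are integral and separated, and points are closed points. A smooth
center may be empty or have components of different dimensions; its blow-up is
the composite of the blow-ups of its components.

A reduced divisor $D$ on a smooth variety has \emph{simple normal crossings}, or
is \emph{snc}, if at each point it is defined by a product of members of a
regular system of parameters. A smooth center \emph{has normal crossings with}
$D$ if, at each of its points, the parameters can be chosen so that some of them
also generate its ideal. For normal crossings divisors that are not simple, both
conditions are understood \'etale locally.

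A \emph{$K^*$-variety} is a variety $B$ with a nontrivial action of $K^*$. A
function $f$ has \emph{weight} $d$ if $f(tb)=t^df(b)$. As in \cite{W00}, put
\begin{align*}
B_-&=\{b\in B\mid \textstyle\lim_{t\to0}tb\text{ does not exist}\},\\
B_+&=\{b\in B\mid \textstyle\lim_{t\to\infty}tb\text{ does not exist}\}.
\end{align*}
If there are no fixed points, then $B_-=B_+=B$. By the valuative criterion,
\begin{equation}\label{eq:proper}
B'_\pm=g^{-1}(B_\pm)\quad\text{for every proper equivariant }g\colon B'\to B.
\end{equation}

\begin{definition}
The \emph{level} of a $K^*$-variety is the supremum of the orders of its finite
isotropy groups.
\end{definition}

We say that $B$ has a \emph{good quotient} $Q=B\git K^*$ if $B=\Spec_Q\cA$,
where $Q$ is a variety, $\cA=\bigoplus_{d\in\ZZ}\cA_d$ is graded by weight, and
$\cA_0=\cO_Q$. In that case each fiber of $B\to Q$ contains exactly one closed
orbit, and closed invariant sets have closed images. Hence a closed invariant
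set which misses the closed orbit over $p\in Q$ disappears when $Q$ is shrunk
around $p$. Moreover, $B_+$ (respectively $B_-$) is the open set where some local
section of $\cA$ of positive (respectively negative) weight is nonzero. These
sets have good quotients
$$B_\pm/K^*=\Proj_Q\bigoplus_{d\ge0}\cA_{\pm d},$$
whose fibers are orbits.

We use Gordan's lemma without further mention: in a finitely generated
$\ZZ^k$-graded algebra, the components whose degrees lie in a rational
polyhedral cone form a finitely generated subalgebra.

\subsection{Quoted results}\label{se:quoted}

\begin{theorem}[Canonical resolution and principalization
\cite{Hir,BM,W05,Kol07}]\label{th:resolution}
\leavevmode
\begin{enumerate}
\item Every variety is made smooth by a sequence of blow-ups whose centers lie
over its singular locus.
\item For a proper closed subscheme $F$ of a smooth variety, there is a sequence
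of blow-ups with smooth centers lying over $F$, after which the preimage of $F$
is supported on an snc divisor and contains it.
\end{enumerate}
These sequences can be chosen to commute with smooth morphisms, up to blow-ups
of the empty set. Their centers are then invariant under any algebraic group
which acts on the variety and, in case (2), preserves $F$.
\end{theorem}

\begin{theorem}[Luna's fundamental lemma \cite{Luna}]\label{th:Luna}
Let $x\colon B\to L$ be an equivariant morphism of smooth affine
$K^*$-varieties which is \'etale at $b\in B$. Suppose that the orbits of $b$ and
$x(b)$ are closed, and that $x$ is injective on the orbit of $b$. Then, after
shrinking $Q=B\git K^*$ around the image of $b$, the morphism $Q\to L\git K^*$
is \'etale and $B=Q\times_{L\git K^*}L$.
\end{theorem}

If $U$ is a dense open subset of a variety, a \emph{$U$-blow-up} is the blow-up
of a coherent ideal whose zero set is disjoint from $U$.

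\begin{theorem}[Raynaud--Gruson {\cite[Part I, 5.1.4 and 5.7.12]{RG}}]
\label{th:RG}
A composite of $U$-blow-ups is a $U$-blow-up. If a proper morphism of varieties
$V'\to V$ is an isomorphism over $U\subset V$, then some $U$-blow-up of $V$
factors through $V'$.
\end{theorem}

\subsection{Charts}

\begin{lemma}\label{le:chart}
Let $B$ be a smooth $K^*$-variety of dimension $n$ with a good quotient $Q$. Let
$D$ be an invariant snc divisor, and let $C$ be an invariant smooth center having
normal crossings with $D$. After shrinking $Q$ around any given point $p$, there
are functions $x_1,\ldots,x_n$ on $B$, of weights $a_1,\ldots,a_n$, which define
a morphism $x\colon B\to L$ of one of two types:
\begin{enumerate}
\item[(a)] $L=\bA^n$, and the origin is the image of a fixed point over $p$;
\item[(b)] $L=K^*\times\bA^{n-1}$, with $a_1>0$ and $0\le a_i<a_1$ for $i\ge2$.
\end{enumerate}
The morphism $Q\to L\git K^*$ is \'etale and $B=Q\times_{L\git K^*}L$. The
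divisor $D$ is defined by a product of some of the $x_i$, and $C$ is either
empty or defined by some of the $x_i$. All $|a_i|$ are at most the level of $B$.
\end{lemma}

\begin{proof}
Let $O$ be the closed orbit over $p$, and let $b\in O$. The components of $C$ and
the components $D_j$ of $D$ are invariant. We may therefore assume that $Q$ is
affine and that all these components contain $O$.

The ideals of $D_j$, $C$ and $O$ are homogeneous, so their conormal spaces at $b$
are spanned by differentials of homogeneous elements. Choose for each $D_j$ a
homogeneous element of its ideal with nonzero differential at $b$. If
$C\ne\emptyset$, take those for which $D_j\supset C$, and complete them by
homogeneous elements of the ideal of $C$ to a basis of its conormal space. By the
normal crossings assumption, all the functions chosen so far have independent
differentials. Complete them by homogeneous elements of the ideal of $O$ to a
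basis of the conormal space of $O$.

If $b$ is fixed, call these functions $x_1,\ldots,x_n$. Otherwise call them
$x_2,\ldots,x_n$. In this case $K[O]=K[u,u^{-1}]$, where the weight $a_1$ of $u$
is the order of the isotropy group of $b$. Lift $u$ to a homogeneous function
$x_1$, and shrink $Q$ so that $x_1$ is invertible. Multiplying the other $x_i$ by
powers of $x_1$ gives $0\le a_i<a_1$.

In both cases $x$ is \'etale at $b$ and maps $O$ isomorphically onto a closed
orbit, so Theorem~\ref{th:Luna} applies. The functions chosen for $D_j$, or for
$C$, now define a smooth subscheme whose component through $O$ is $D_j$, or $C$.
Shrinking $Q$ removes the other components.

The bound on the weights is clear in type (b). In type (a), if $a_i\ne0$, the
$x_i$-axis lies in the fiber of $L\to L\git K^*$ through the origin. This fiber
is isomorphic to the fiber of $B$ over $p$. So $B$ has an isotropy group of order
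$|a_i|$.
\end{proof}

We call $x$ a \emph{chart}. It is \'etale, it preserves isotropy groups, and
$B_\pm=x^{-1}(L_\pm)$. Good quotients, blow-ups and closures commute with the
\'etale base change $Q\to L\git K^*$, so they can be computed on $L$.

\subsection{Actions of level one}

\begin{lemma}\label{le:flip}
Let $B$ be a smooth $K^*$-variety of level one with a good quotient, such that
$B_+$ and $B_-$ are nonempty. Let $D$ be an invariant snc divisor. Put
$$V^\pm=B_\pm/K^*,\qquad D^\pm=(D\cap B_\pm)/K^*,\qquad
C^\pm=(B_\pm\setminus B_\mp)/K^*,$$
with reduced structures. Then $V^\pm$ is smooth, $D^\pm$ is an snc divisor, and
$C^\pm$ is a smooth center having normal crossings with $D^\pm$. The identity of
$(B_+\cap B_-)/K^*$ extends to an isomorphism
$\bl_{C^+}V^+\simeq\bl_{C^-}V^-$.
\end{lemma}

\begin{proof}
It suffices to treat $B=L$. In type (b) we have $a_1=1$, so
$V^+=V^-=\bA^{n-1}$ and $C^\pm=\emptyset$.

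In type (a), denote the coordinates of weights $1$, $-1$, $0$ by $x_\alpha$,
$y_\beta$, $z_\gamma$. The variety $V^+$ is covered by affine spaces, one for
each $i$, with coordinates
$$x_\alpha/x_i\ (\alpha\ne i),\qquad x_iy_\beta,\qquad z_\gamma.$$
Here $D^+$ is a union of coordinate hyperplanes, and $C^+$ is defined by the
coordinates $x_iy_\beta$. Hence $\bl_{C^+}V^+$ is covered by affine spaces, one
for each pair $(i,j)$, with coordinates
$$x_\alpha/x_i\ (\alpha\ne i),\qquad y_\beta/y_j\ (\beta\ne j),\qquad
x_iy_j,\qquad z_\gamma.$$
This description is symmetric in $x$ and $y$.
\end{proof}

\section{Birational cobordisms}

In this section and the next we fix a complete variety $X$ and a smooth dense
open subset $U\subset X$.

\subsection{Cobordisms and Seifert bundles}
We use the following form of the notion introduced in \cite{W00}.

\begin{definition}\label{de:cobordism}
A \emph{cobordism} is a smooth $K^*$-variety $B=\Proj_Q\cR$, where
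\begin{enumerate}
\item $Q\to X$ is a projective morphism of varieties and an isomorphism over $U$;
\item $\cR=\bigoplus_{d\in\ZZ,\,q\ge0}\cR_{d,q}$ is a finitely generated
quasicoherent bigraded $\cO_Q$-algebra without zero divisors, with
$\cR_{0,0}=\cO_Q$; the $\Proj$ is taken with respect to $q$, and $d$ is the
weight of the action;
\item the preimage of $U$ in $B$ is identified, equivariantly and over $U$, with
$U\times K^*$, and its complement $\partial B$ is an snc divisor.
\end{enumerate}
It is \emph{elementary} if $B=\Spec_Q\cA$ has good quotient $Q$. (Take
$\cR=\cA[s]$, with $s$ of bidegree $(0,1)$.) A \emph{Seifert bundle} is an
elementary cobordism without fixed points.
\end{definition}

We identify two elementary cobordisms if the identity of $U\times K^*$ extends to
an isomorphism between them. This identifies their good quotients too.

A \emph{permissible center} in a cobordism $B$ is an invariant smooth center
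$C\subset\partial B$ having normal crossings with $\partial B$. If $B$ is
elementary, then $\bl_CB=\Proj_Q\bigoplus_q\cI_C^q$ is again a cobordism.

\subsection{Decomposition of a cobordism}
Let $B=\Proj_Q\cR$ be a cobordism. A local section of $\cR_{d,q}$ with $q>0$ is
said to have \emph{slope} $d/q$. For $r\in\QQ$, let $B(r)\subset B$ be the open
set where some local section of slope $r$ is nonzero.

\begin{lemma}\label{le:decomposition}
\leavevmode
\begin{enumerate}
\item Each $B(r)$ is an elementary cobordism.
\item We have $B(r)_\pm=B(r\pm\varepsilon)$ for small rational $\varepsilon>0$,
and $B_\pm=B(r)$ for $\pm r\gg0$.
\item There is a finite subset of $\QQ$ such that, on each interval of its
complement, $B(r)$ is independent of $r$ and is a Seifert bundle.
\end{enumerate}
\end{lemma}

\begin{proof}
For $b\in B$, let $\sigma_b\subset\QQ^2$ be the cone spanned by the bidegrees of
the homogeneous local sections of $\cR$ which are nonzero at $b$. Given local
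homogeneous generators of $\cR$, this cone is spanned by the bidegrees of those
generators which are nonzero at $b$. So it is polyhedral, and only finitely many
such cones occur. Consequently
$$I_b:=\{r\mid b\in B(r)\}=\{r\mid(r,1)\in\sigma_b\}$$
is a nonempty closed interval, and these intervals have finitely many endpoints
in all. On each interval containing no endpoint, $B(r)$ is constant.

The interval $I_b$ is unbounded above if and only if some section of bidegree
$(d,0)$ with $d>0$ is nonzero at $b$. By \eqref{eq:proper}, applied to
$B\to\Spec_Q\bigoplus_d\cR_{d,0}$, this means that $b\in B_+$. Likewise $I_b$ is
unbounded below if and only if $b\in B_-$. This proves the second half of (2).
The orbits in $U\times K^*$ are closed, so it also shows that
$U\times K^*\subset B(r)$ for all $r$.

The set $B(r)$ is covered by the affine sets $\{f\ne0\}$, where $f$ is a section
of slope $r$ over an affine open subset of $Q$. Their rings of invariants are the
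coordinate rings of the standard affine cover of
$$Q(r)=\Proj_Q\bigoplus_{q\ge0,\ rq\in\ZZ}\cR_{rq,q}.$$
Thus $Q(r)$ is a good quotient of $B(r)$. It is projective over $Q$, and its part
over $U$ is $(U\times K^*)/K^*=U$. This proves (1).

The homogeneous functions on $\{f\ne0\}$ have the form $g/f^k$ with $k>0$. Such a
function has positive weight exactly when $g$ has slope greater than $r$. Hence
$b\in B(r)_+$ if and only if $I_b$ contains both $r$ and a larger number. For
small $\varepsilon$ this says that $r+\varepsilon\in I_b$. The case of $B(r)_-$
is symmetric, and (2) follows. If $r$ is not an endpoint, then $B(r)_+=B(r)$, so
$B(r)$ has no fixed points. This proves (3).
\end{proof}

In particular $B_-$ and $B_+$ are Seifert bundles. Also, if $C$ is a permissible
center in a Seifert bundle $P$, then $\bl_CP$ is a cobordism without fixed
points. So $\bl_CP=(\bl_CP)_+$ is a Seifert bundle. Its level is at most that of
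$P$, since it maps equivariantly to $P$.

\begin{definition}\label{de:equivalence}
For $m\ge1$, let $\sim_m$ be the smallest equivalence relation on Seifert bundles
of level at most $m$ such that
\begin{enumerate}
\item $B_-\sim_mB_+$ for every elementary cobordism $B$ of level at most $m$;
\item $\bl_CP\sim_mP$ for every Seifert bundle $P$ of level at most $m$ and every
permissible center $C\subset P$.
\end{enumerate}
\end{definition}

By Lemma~\ref{le:decomposition}, relation (1) then holds for every cobordism of
level at most $m$.

\subsection{Existence of a cobordism}

\begin{proposition}\label{pr:existence}
Let $Z\to X$ be a $U$-blow-up. Suppose that $X$ and $Z$ are smooth and that
$X\setminus U$ and $Z\setminus U$ are snc divisors. Then there are Seifert
bundles $P$ and $P'$ of level one, with quotients $X$ and $Z$, such that
$P\sim_mP'$ for some $m$.
\end{proposition}

\begin{proof}
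Write $Z=\bl_{\cI}X$, with $\cI$ trivial on $U$, and put
$$E=\Spec_X\cO_X[t^{-1},\cI t],$$
where $t$ has weight one. The part of $E$ over $U$ is $U\times K^*$. The set
$P:=E_-$ is $X\times K^*$. The set $P':=E_+$ is covered by the spectra of the
rings $\cO_X[\cI/f][(ft)^{\pm1}]$, for nonzero local sections $f$ of $\cI$. So it
is a principal $K^*$-bundle over $Z$. Both $P$ and $P'$ are Seifert bundles of
level one.

Apply Theorem~\ref{th:resolution}(1) to $E$, and then
Theorem~\ref{th:resolution}(2) to the reduced complement of $U\times K^*$. The
result $g\colon B\to E$ is a composite of blow-ups of invariant ideals, so there
is an equivariant $g$-ample line bundle $\cL$. Therefore $B$ is a cobordism, with
$Q=X$ and with $\cR=\cO_E\oplus\bigoplus_{q>0}g_*\cL^q$ regarded as an algebra on
$X$. Its level $m$ is finite, because finitely many charts of the sets $B(r)$
cover $B$. Thus $B_-\sim_mB_+$.

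By \eqref{eq:proper} and functoriality, $B_-\to P$ is the canonical
principalization of $\partial P$. Its centers are smooth and invariant, and lie
over $\partial P$. It remains to see that they have normal crossings with the
boundary. Locally, $\partial P$ is the preimage of a union of coordinate
hyperplanes under an \'etale map to an affine space. The canonical
principalization of that union is equivariant under the diagonal torus. So its
centers are disjoint unions of orbit closures in smooth toric varieties, and
these have normal crossings with every reduced invariant divisor. Hence
$B_-\sim_1P$, and in the same way $B_+\sim_1P'$.
\end{proof}

\section{Lowering the level}\label{se:lower}

Fix an integer $m\ge2$.

\subsection{The rounded algebra}

\begin{definition}
Let $A=\bigoplus_{d\in\ZZ}A_d$ be a graded ring. Its \emph{rounded algebra} is
the subring
$$A^\sharp=A_0\bigl[\,s,\ A_d\,s^{\fl{d/m}}\ (d\in\ZZ)\,\bigr]
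\subset A[s,s^{-1}].$$
It is bigraded: for $f\in A_d$, the element $fs^q$ has bidegree $(d,q)$.
\end{definition}

The formation of $A^\sharp$ commutes with flat base change over $A_0$. For
$k\in\ZZ$ and nonzero $f\in A_{km}$ we have, if $A$ is a domain,
\begin{equation}\label{eq:localize}
A^\sharp_{km,k}=A_{km}s^k,\qquad A[1/f]^\sharp=A^\sharp[1/(fs^k)].
\end{equation}
The first equality is immediate. The second follows from
$\fl{(d-jkm)/m}=\fl{d/m}-jk$.

Let $B=\Spec_Q\cA$ be an elementary cobordism of level at most $m$, and put
$$W(B)=\Spec_Q\cA^\sharp.$$
The bigrading defines an action of the torus $T=K^*\times H$, where the factor
$H\simeq K^*$ corresponds to $q$.

\begin{lemma}\label{le:W}
Let $x\colon B\to L$ be a chart, and put $\xi_i=x_is^{\fl{a_i/m}}$. Over this
chart $W(B)=Q\times_{L\git K^*}W(L)$, where $W(L)=\Spec K[L]^\sharp$ is the
following open subset of the affine space with coordinates
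$s,\xi_1,\ldots,\xi_n$:
$$W(L)=\begin{cases}
\bA^{n+1}&\text{in type (a)},\\
\{\xi_1\ne0\}&\text{in type (b) with }a_1=m,\\
\{s\xi_1\ne0\}&\text{in type (b) with }a_1<m.
\end{cases}$$
Consequently $W(B)$ is a smooth variety on which $H$ acts with level one. The
preimage of $U$ is $U\times K^*\times H$, and its complement is an snc divisor.
\end{lemma}

\begin{proof}
The fiber product formula is flat base change. If a monomial $x^\alpha$ with
nonnegative exponents has weight $d$, then
$$\sum_i\alpha_i\fl{a_i/m}\le\fl{d/m}.$$
So $x^\alpha s^{\fl{d/m}}=\xi^\alpha s^e$ with $e\ge0$. This settles type (a). In
type (b) with $a_1=m$, the inequality holds also for $\alpha_1<0$, and
$\xi_1^{-1}=x_1^{-1}s^{-1}$ is one of the generators. In type (b) with $a_1<m$,
both $x_1$ and $x_1^{-1}s^{-1}$ are generators. Then $s$ is invertible and
$K[L]^\sharp=K[L][s,s^{-1}]$.

Since $|a_i|\le m$, the coordinates have $H$-weights $0$ or $\pm1$. Hence $H$
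acts with level one. The open set $\{s\ne0\}$ of $W(B)$ is $B\times H$. It
contains the preimage of $U$, because over $U$ there is a unit of weight $1<m$.
So if $\partial B$ is defined by $\prod_{i\in I}x_i$, the complement of that
preimage is defined by $s\prod_{i\in I}\xi_i$.
\end{proof}

\subsection{The isotropy estimate}

\begin{lemma}\label{le:isotropy}
Suppose that a local section of $\cA^\sharp_{d,q}$ with $d>mq$ is nonzero at
$w\in W(B)$. If the isotropy group $T_w$ is finite, its order is less than $m$.
\end{lemma}

\begin{proof}
We work in a chart. We first find an index $i$ with $\xi_i(w)\ne0$ and
$0<|a_i|<m$. In type (b) with $a_1<m$, take $i=1$. In the other cases, use a
monomial in $K[W(L)]$ of bidegree $(d,q)$ which is nonzero at $w$. The linear
form $d-mq$ is positive on this monomial. It is negative on $s$, whose exponent
is nonnegative, and it vanishes on each $\xi_j$ with $m\mid a_j$. So the monomial
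contains some $\xi_i$ with $m\nmid a_i$, as required.

Put $a=a_i$ and $v(b)=(b,\fl{b/m})$. The group $T_w$ is the common kernel of the
characters of the coordinates which are nonzero at $w$. Since it is finite, one
of these characters, say $e$, is linearly independent of $v(a)$. Then
$|T_w|\le|\det(v(a),e)|$. Either $e=(0,1)$, and the determinant is $a$, or
$e=v(b)$ with $|b|\le m$. In the latter case the determinant
$a\fl{b/m}-b\fl{a/m}$ is given by the table
$$\begin{array}{c|ccc}
 &-m\le b<0&0\le b<m&b=m\\ \hline
0<a<m&-a&0&a\\
-m<a<0&b-a&b&a+m
\end{array}$$
Every entry has absolute value less than $m$.
\end{proof}

\subsection{Reduction of a Seifert bundle}

\begin{definition}
For a Seifert bundle $P=\Spec_Q\cA$ of level at most $m$, put
$$P^\flat=W(P)\git H=\Spec_Q\bigoplus_{d\in\ZZ}\cA^\sharp_{d,0},\qquad
\Phi(P)=(P^\flat)_+.$$
\end{definition}

\begin{lemma}\label{le:Phi}
Over a chart of $P$ with $a_1<m$, we have $P^\flat=P$. Over a chart with
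$a_1=m$, the variety $P^\flat$ is the base change of the affine space with
coordinates
$$x_1^{-1},x_2,\ldots,x_n\quad\text{of weights}\quad-m,a_2,\ldots,a_n.$$
Consequently $P^\flat$ is an elementary cobordism with $(P^\flat)_-=P$. The
Seifert bundle $\Phi(P)$ has level less than $m$, and $\Phi(P)=P$ if $P$ has
level less than $m$.
\end{lemma}

\begin{proof}
All charts of $P$ are of type (b). Take $H$-invariants in Lemma~\ref{le:W}. For
$a_1<m$ we get $K[L]$. For $a_1=m$ we get
$$K[s,(x_1s)^{\pm1},x_2,\ldots,x_n]^H=K[x_1^{-1},x_2,\ldots,x_n].$$
In the second case $x_1^{-1}$ is the only coordinate of negative weight. So
$(P^\flat)_-=P$, and $\partial P^\flat=\partial P\cup\{x_1^{-1}=0\}$ is snc. In
both cases, each point of $(P^\flat)_+$ has a nonzero coordinate whose weight
lies strictly between $0$ and $m$. This bounds the level. If $P$ has level less
than $m$, only the first case occurs.
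\end{proof}

\subsection{Reduction of a cobordism}

\begin{proposition}\label{pr:cobordism}
If $B$ is a cobordism of level at most $m$, then
$\Phi(B_-)\sim_{m-1}\Phi(B_+)$.
\end{proposition}

\begin{proof}
By Lemma~\ref{le:decomposition} we may assume that $B=\Spec_Q\cA$ is elementary.

\smallskip\noindent{\bf Step 1.} \emph{Two cobordisms with a common blow-up.}
By Lemma~\ref{le:W}, we can apply Lemma~\ref{le:flip} to the action of $H$ on
$W(B)$, with $D$ the complement of $U\times K^*\times H$. The two quotients are
$$M^\pm=\Proj_Q\cR^\pm,\qquad\text{where }
\cR^\pm_{d,q}=\cA^\sharp_{d,\pm q}\text{ for }q\ge0.$$
They are smooth, their parts over $U$ are $U\times K^*$, and the complements are
snc. So they are cobordisms. The centers given by Lemma~\ref{le:flip} are
disjoint from $U\times K^*$, and they are invariant because $K^*$ commutes with
$H$. So they are permissible. Let $N$ be the common blow-up. By
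\eqref{eq:proper}, $N_+$ is the blow-up of each of $(M^+)_+$ and $(M^-)_+$ at a
permissible center.

\smallskip\noindent{\bf Step 2.} \emph{We have $M^+(m)=(B_+)^\flat$ and
$M^-(-m)=(B_-)^\flat$.}
Let $A$ be the ring of sections of $\cA$ over an affine open subset of $Q$, and
work over this subset. Let $f$ run through the nonzero elements of $A_{km}$, for
all $k>0$. By the first equality in \eqref{eq:localize}, $M^+(m)$ is covered by
the spectra of the rings $A^\sharp[1/(fs^k)]^H$. The sets $\Spec A[1/f]$ are the
preimages in $B_+$ of an affine cover of $B_+/K^*$. So $(B_+)^\flat$ is covered
by the spectra of the rings $(A[1/f]^\sharp)^H$. By the second equality in
\eqref{eq:localize}, these are the same subrings of $K(B)$. The same argument
with $k<0$ treats $M^-(-m)$. Lemma~\ref{le:decomposition}(2) now gives
$$\Phi(B_+)=M^+(m+\varepsilon),\qquad\Phi(B_-)=M^-(-m+\varepsilon).$$

\smallskip\noindent{\bf Step 3.} \emph{The level of $M^\pm(r)$ is less than $m$
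for $r>\pm m$.}
A point of $M^\pm(r)$ is a free $H$-orbit $Hw\subset W(B)$, and its isotropy
group in $K^*$ is isomorphic to $T_w$. Some section of $\cA^\sharp$, whose
bidegree $(d,q)$ is a positive multiple of $(r,\pm1)$, is nonzero at $w$. The
inequality $r>\pm m$ says that $d>mq$, so Lemma~\ref{le:isotropy} applies.

\smallskip
Now let $r$ increase from $\pm m+\varepsilon$ to $+\infty$ in each of the two
cobordisms. Lemma~\ref{le:decomposition} and the three steps give
$$\Phi(B_-)\sim_{m-1}(M^-)_+\sim_{m-1}N_+\sim_{m-1}(M^+)_+\sim_{m-1}\Phi(B_+).
\qedhere$$
\end{proof}

\subsection{Reduction of a blow-up}

\begin{proposition}\label{pr:blowup}
If $C$ is a permissible center in a Seifert bundle $P$ of level at most $m$, then
$\Phi(\bl_CP)\sim_{m-1}\Phi(P)$.
\end{proposition}

\begin{proof}
Let $\overline C$ be the closure of $C$ in $P^\flat$. Use charts adapted to
$\partial P$ and $C$. By Lemma~\ref{le:Phi}, in each chart $\overline C$ is empty
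or defined by some of $x_2,\ldots,x_n$. So $\overline C$ is permissible, and
$B=\bl_{\overline C}P^\flat$ is a cobordism.

We claim that $B$ has level at most $m$. Over a chart with $a_1<m$ this holds
because $B$ maps to $P$. Over a chart with $a_1=m$, the standard coordinates on
the blow-up have weights among $-m$, $a_i$ and $a_i-a_j$, with $i,j\ge2$. These
are at most $m$ in absolute value, since $0\le a_i,a_j<m$.

By \eqref{eq:proper}, $B_-=\bl_CP$, and $B_+$ is the blow-up of $\Phi(P)$ at a
permissible center. In particular $B_+$ has level less than $m$.
Proposition~\ref{pr:cobordism} gives
$$\Phi(\bl_CP)=\Phi(B_-)\sim_{m-1}\Phi(B_+)=B_+\sim_{m-1}\Phi(P).\qedhere$$
\end{proof}

\begin{theorem}\label{th:lower}
Let $P$ and $P'$ be Seifert bundles of level less than $m$. If $P\sim_mP'$, then
$P\sim_{m-1}P'$.
\end{theorem}

\begin{proof}
Apply $\Phi$ to every term of a chain of the moves of
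Definition~\ref{de:equivalence} joining $P$ to $P'$. By
Propositions~\ref{pr:cobordism} and~\ref{pr:blowup}, consecutive terms become
$\sim_{m-1}$-equivalent. By Lemma~\ref{le:Phi}, the two ends do not change.
\end{proof}

\section{Weak factorization theorem}

\subsection{Reduction to the blow-up of an ideal}
The following reduction is standard (compare \cite{W03,AKMW}). We include its
proof.

\begin{lemma}\label{le:roof}
Let $X$ and $Y$ be complete varieties with a common smooth dense open subset $U$.
There is a smooth variety $Z$ which is a $U$-blow-up of both $X$ and $Y$, and in
which $Z\setminus U$ is an snc divisor.
\end{lemma}

\begin{proof}
The closure of $U$ in $X\times Y$ is proper over each factor and is an
isomorphism over $U$ in each. By Theorem~\ref{th:RG}, there is a $U$-blow-up $X'$
of $X$ which maps to $Y$. By the same theorem, there is a $U$-blow-up
$Y'=\bl_{\cJ}Y$ which maps to $X'$. The universal property of blowing up gives
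morphisms in both directions between $Y'$ and $\bl_{\cJ\cO_{X'}}X'$, and they are
the identity on $U$. So these varieties coincide, and $Y'$ is also a $U$-blow-up
of $X$. To obtain $Z$, resolve $Y'$ and principalize the complement of $U$, by
Theorem~\ref{th:resolution}. Both operations consist of $U$-blow-ups.
\end{proof}

\subsection{Proof of the Weak Factorization Theorem}

\leavevmode\par\smallskip
\noindent{\bf Step 1.} \emph{We may assume that $X\setminus U$ and
$Y\setminus U$ are snc divisors.}
For part (1), apply Theorem~\ref{th:resolution}(2) to these two closed sets.

For part (2), suppose that $D=X\setminus U$ has normal crossings but is not snc.
For $k=\dim X,\ldots,2$ in turn, blow up the set of points lying on $k$ branches
of the strict transform of $D$. At that stage no point lies on more than $k$
branches. So the center is \'etale locally an intersection of $k$ branches; it is
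smooth and has normal crossings with the total transform of $D$. At the end, the
strict transforms of $D$ and of all the exceptional divisors are smooth. Hence
the reduced total transform is snc. Do the same for $Y$.

\smallskip\noindent{\bf Step 2.} \emph{A chain of level one.}
Take $Z$ as in Lemma~\ref{le:roof}; it will be the variety $X_j$ of part (3). By
symmetry, it suffices to join $X$ to $Z$ by a chain which satisfies (1) and (2)
and consists of varieties projective over $X$. Proposition~\ref{pr:existence}
gives Seifert bundles $P\sim_mP'$ of level one, with quotients $X$ and $Z$.
Applying Theorem~\ref{th:lower} for $m,m-1,\ldots,2$ gives $P\sim_1P'$.

\smallskip\noindent{\bf Step 3.} \emph{Passing to quotients.}
Choose a chain of moves of level one from $P$ to $P'$. Every chart of a Seifert
bundle in this chain has $a_1=1$, so the bundle is locally $Q\times K^*$. Its
quotient $Q$ is therefore smooth, and $Q\setminus U$ is snc. By
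Definition~\ref{de:cobordism}, $Q$ is projective over $X$, hence complete.

A permissible center is the preimage of a smooth center in $Q\setminus U$ having
normal crossings with $Q\setminus U$. So a move of
Definition~\ref{de:equivalence}(2) induces on the quotients a blow-up of the
required kind. By Lemma~\ref{le:flip}, a move of
Definition~\ref{de:equivalence}(1) induces one such blow-up and one such
blow-down. Their centers avoid $U$, because $U\times K^*\subset B_+\cap B_-$.
This proves Theorem~\ref{th:main}.\qed

\section{Comparison with other proofs}\label{se:comparison}

\subsection{What is borrowed}
The use of $K^*$-cobordisms, and their local description by Luna's lemma, are due
to W{\l}odarczyk \cite{W00}, following Morelli \cite{Mor}. The variety $E$ in
Proposition~\ref{pr:existence} is an affine form of Abramovich's construction of
a cobordism (see \cite{W00,AKMW}). Extended Rees algebras are used in the same
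way in the cobordant blow-ups of \cite{W22}. The treatment of the boundary by
canonical principalization follows \cite{W03}.

Lemmas~\ref{le:flip} and~\ref{le:decomposition} are standard facts on the
variation of quotients \cite{GS,BP,Tha,DH}, a theory applied to factorization in
\cite{AKMW,HK}. Actions of level one are called equalized in \cite{ORSW}. The
name Seifert bundle follows \cite{Kol04}.

The operation $\Phi$ on a single Seifert bundle is classical in substance. On the
quotient it is the weighted blow-up of the cyclic singularity
$\frac1m(a_2,\ldots,a_n)$ with weights $a_i/m$. This is a usual step in toric
resolution \cite{KKMS}. See also Fujiki \cite{Fuj} on cyclic singularities, and
Niederkr\"uger and Pasquotto \cite{NP} on the removal of isotropy from a regular
level of a Hamiltonian circle action.

In the toric setting the level is a largest determinant. Induction on that
determinant occurs already in \cite{W97,Mor}. A similar induction, on the largest
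coordinate of a fixed lattice vector, is used in \cite{TZ}.

\subsection{What is new}
We have not found in the literature the rounded algebra of a cobordism, or the
fact that the two moves of Definition~\ref{de:equivalence} are together preserved
by $\Phi$ with a drop of level (Propositions~\ref{pr:cobordism}
and~\ref{pr:blowup}). These replace the two long parts of the earlier proofs.

The first part is combinatorial. The $\pi$-desingularization of
\cite{Mor,AMR,W03,W09} subdivides a singular cone at an unspecified lattice point
of its fundamental parallelepiped. This can increase the determinants of
neighboring cones, so the algorithm needs preparatory subdivisions and a
classification of dependent cones into several types. Here every isotropy group
is kept as a subgroup of the same $K^*$, and this singles out one lattice point.
For that point, Lemma~\ref{le:isotropy} shows that all the relevant determinants
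drop at once.

The second part is globalization. It is carried out by stable valuations in
\cite{W03,W09}, and by torification followed by toroidal factorization in
\cite{AKMW,AT}. Here there is nothing to glue: $\cA^\sharp$ is defined by the
grading alone, and charts serve only to check its properties.

\begin{thebibliography}{99}

\bibitem{AKMW} D.~Abramovich, K.~Karu, K.~Matsuki and J.~W{\l}odarczyk,
\emph{Torification and factorization of birational maps},
J. Amer. Math. Soc. \textbf{15} (2002), 531--572.

\bibitem{AMR} D.~Abramovich, K.~Matsuki and S.~Rashid,
\emph{A note on the factorization theorem of toric birational maps after Morelli
and its toroidal extension}, Tohoku Math. J. \textbf{51} (1999), 489--537.

\bibitem{AT} D.~Abramovich and M.~Temkin,
\emph{Functorial factorization of birational maps for qe schemes in
characteristic $0$}, Algebra Number Theory \textbf{13} (2019), 379--424.

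\bibitem{AP} K.~Adiprasito and I.~Pak,
\emph{All triangulations have a common stellar subdivision}, arXiv:2404.05930.

\bibitem{BM} E.~Bierstone and P.~Milman,
\emph{Canonical desingularization in characteristic zero by blowing up the
maximum strata of a local invariant}, Invent. Math. \textbf{128} (1997),
207--302.

\bibitem{BP} M.~Brion and C.~Procesi,
\emph{Action d'un tore dans une vari\'et\'e projective},
Progr. Math. \textbf{92}, Birkh\"auser, 1990, 509--539.

\bibitem{DH} I.~Dolgachev and Y.~Hu,
\emph{Variation of geometric invariant theory quotients},
Publ. Math. IH\'ES \textbf{87} (1998), 5--56.

\bibitem{Fuj} A.~Fujiki,
\emph{On resolutions of cyclic quotient singularities},
Publ. Res. Inst. Math. Sci. \textbf{10} (1974), 293--328.

\bibitem{GS} V.~Guillemin and S.~Sternberg,
\emph{Birational equivalence in the symplectic category},
Invent. Math. \textbf{97} (1989), 485--522.

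\bibitem{Hir} H.~Hironaka,
\emph{Resolution of singularities of an algebraic variety over a field of
characteristic zero I, II}, Ann. of Math. \textbf{79} (1964), 109--326.

\bibitem{HK} Y.~Hu and S.~Keel,
\emph{A GIT proof of W{\l}odarczyk's weighted factorization theorem},
arXiv:math/9904146.

\bibitem{KKMS} G.~Kempf, F.~Knudsen, D.~Mumford and B.~Saint-Donat,
\emph{Toroidal embeddings I}, Lecture Notes in Math. \textbf{339}, Springer,
1973.

\bibitem{Kol04} J.~Koll\'ar, \emph{Seifert $G_m$-bundles}, arXiv:math/0404386.

\bibitem{Kol07} J.~Koll\'ar, \emph{Lectures on resolution of singularities},
Ann. of Math. Stud. \textbf{166}, Princeton Univ. Press, 2007, Chapter~3.

\bibitem{Luna} D.~Luna, \emph{Slices \'etales},
Bull. Soc. Math. France, M\'em. \textbf{33} (1973), 81--105.

\bibitem{Mor} R.~Morelli, \emph{The birational geometry of toric varieties},
J. Algebraic Geom. \textbf{5} (1996), 751--782.

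\bibitem{NP} K.~Niederkr\"uger and F.~Pasquotto,
\emph{Resolution of symplectic cyclic orbifold singularities},
J. Symplectic Geom. \textbf{7} (2009), 337--355.

\bibitem{ORSW} G.~Occhetta, E.~A.~Romano, L.~E.~Sol\'a Conde and
J.~A.~Wi\'sniewski,
\emph{Small bandwidth $\mathbb{C}^*$-actions and birational geometry},
arXiv:1911.12129.

\bibitem{RG} M.~Raynaud and L.~Gruson,
\emph{Crit\`eres de platitude et de projectivit\'e},
Invent. Math. \textbf{13} (1971), 1--89.

\bibitem{Tha} M.~Thaddeus, \emph{Geometric invariant theory and flips},
J. Amer. Math. Soc. \textbf{9} (1996), 691--723.

\bibitem{TZ} Y.~Tschinkel and Z.~Zhang,
\emph{Oda's conjecture in dimension $3$}, arXiv:2612.15257.

\bibitem{W97} J.~W{\l}odarczyk,
\emph{Decomposition of birational toric maps in blow-ups and blow-downs},
Trans. Amer. Math. Soc. \textbf{349} (1997), 373--411.

\bibitem{W00} J.~W{\l}odarczyk,
\emph{Birational cobordisms and factorization of birational maps},
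J. Algebraic Geom. \textbf{9} (2000), 425--449.

\bibitem{W03} J.~W{\l}odarczyk,
\emph{Toroidal varieties and the weak factorization theorem},
Invent. Math. \textbf{154} (2003), 223--331; arXiv:math/9904076.

\bibitem{W05} J.~W{\l}odarczyk,
\emph{Simple Hironaka resolution in characteristic zero},
J. Amer. Math. Soc. \textbf{18} (2005), 779--822.

\bibitem{W09} J.~W{\l}odarczyk, \emph{Simple constructive weak factorization},
Proc. Sympos. Pure Math. \textbf{80}, Part 2, Amer. Math. Soc., 2009;
arXiv:math/0601649.

\bibitem{W22} J.~W{\l}odarczyk, \emph{Functorial resolution by torus actions},
arXiv:2203.03090.

\end{thebibliography}

\end{document}
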